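\documentclass{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Sh}{\mathcal{S}}
\newcommand{\TT}{\mathfrak{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator*{\Res}{Res}

\title{Homologically tight boundaries and a mean value formula for the
  stable norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  A family of boundaries of a map, or of a hyperbolic surface, is
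  homologically tight if no shorter cycle is homologous to it. We enumerate
  the maps of arbitrary topology whose boundaries form two such families,
  with arbitrary weights on inner faces. The answer is diagonal in the basis
  of Schur functions. It comes from a decomposition along minimal cuts, in
  which a Jacobi matrix takes the place of the Zhukovsky transformation.
  Using the quasi-polynomiality of the series of maps with tight boundaries,
  we transfer the result to hyperbolic geometry: the Weil--Petersson volume
  of the homologically tight surfaces is an explicit polynomial in the
  boundary lengths. This gives an analogue of Siegel's mean value theorem on
  the moduli space $\M_g$. For every $g\geq2$, the mean number of integral
  homology classes of length at most $L$ is an explicit polynomial of degree
  $g$ in $L^2$. We deduce the mean volume of the unit ball of the stable
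  norm. We also show that the number of simple closed geodesics which are
  shortest in their homology class reaches the order $L^{2g}$ on a set of
  surfaces of positive measure.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Context and motivations}

Most exact results about closed curves on random surfaces concern curves
that are shortest in their \emph{homotopy} class. On a hyperbolic surface
these are the closed geodesics. Mirzakhani~\cite{Mir07} computed the mean
number of simple ones of each topological type from the Weil--Petersson
volumes $V_{g,n}(\ell_1,\ldots,\ell_n)$. On a map, such curves are called
tight~\cite{BGM22}. Bouttier, Guitter and Miermont proved in~\cite{BGM24}
that maps with tight boundaries are counted by the differentials of
topological recursion, expanded in the Zhukovsky variable, and that their
series are quasi-polynomial in the boundary lengths. They also stressed how
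closely this resembles the hyperbolic theory, see~\cite{BZ24}. The analogy
has since been pushed to the level of pair-of-pants
decompositions~\cite{BGMe26}.

The present paper is about curves that are shortest in their \emph{homology}
class. This is the relevant notion when one asks for the narrowest
bottleneck between two sets of boundaries. On a closed surface $X$, the
least length $\|\gamma\|_X$ of a cycle in the class $\gamma\in H_1(X,\Z)$ is
the \emph{stable norm}, studied for surfaces in~\cite{MR95,Mas97,MP17}. Here
infinitely many homotopy classes, of several topological types, compete with
each other. Homological minimality is therefore a metric condition, which
neither Mirzakhani's formula nor topological recursion detects directly.

We show that the homological problem has an exact solution in every
topology, both for maps and for hyperbolic surfaces. Write $V_{g,n}$ for
$V_{g,n}(0,\ldots,0)$, the volume for surfaces with $n$ cusps, and set
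$V_{g,n}=0$ for $g<0$.

\begin{thm}\label{thm:vol}
  Let $2g-2+n>0$, and let $\ell_1,\ldots,\ell_n>0$ satisfy
  $\ell_1+\cdots+\ell_m=\ell_{m+1}+\cdots+\ell_n$. Consider the hyperbolic
  surfaces of genus $g$, with geodesic boundaries of these lengths, on which
  the sum of the first $m$ boundaries has minimal length in its homology
  class. Their Weil--Petersson volume is
  \begin{equation}\label{eq:vol}
    \sum_{k_1,\ldots,k_n\geq0} V_{g-|k|,\,n+2|k|}\,
    \prod_{i=1}^n\frac{(\ell_i/2)^{2k_i}}{(2k_i+1)!},
    \qquad |k|=k_1+\cdots+k_n .
  \end{equation}
\end{thm}

In genus $0$ the volume does not depend on the lengths at all. In general it
has degree $2g$, whereas the full volume has degree $6g-6+2n$. Replacing
each $V_{g-|k|,n+2|k|}$ by $V_{g,n}$ gives
$V_{g,n}\prod_i\frac{\sinh(\ell_i/2)}{\ell_i/2}$, the familiar large genus
approximation of the full volume~\cite{MP19}. Theorem~\ref{thm:vol} is thus
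an exact counterpart of this approximation. Its main consequence is the
following analogue of Siegel's mean value theorem for lattices~\cite{Sie45}.

\begin{thm}[Mean value formula]\label{thm:siegel}
  For every $g\geq2$ and $L\geq0$,
  \begin{equation}\label{eq:siegel}
    \int_{\M_g}\#\{\gamma\in H_1(X,\Z):\|\gamma\|_X\leq L\}\,dX
    =\sum_{j=0}^g(2-4^{1-j})\,\zeta(2j)\,V_{g-j,2j}\,\frac{L^{2j}}{(2j)!}.
  \end{equation}
\end{thm}

To our knowledge, no exact mean value was known for the stable norm in genus
$g\geq2$. The leading coefficient gives the mean volume of the unit ball in
terms of the \emph{planar} volume $V_{0,2g}$. We also count the simple
closed geodesics of length at most $L$ that are shortest in their homology
class. Their number is quadratic in $L$ on a punctured torus~\cite{MR95},
and Massart and Parlier~\cite{MP17} investigated whether quadratic growth
persists in higher genus. We show that it fails on a subset of $\M_g$ of
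positive measure, for every $g\geq2$.

The proofs go through maps. We first enumerate homologically tight maps
(Theorem~\ref{thm:schur}) and find the distribution of the minimal cut
between two boundaries in all genera (Corollary~\ref{cor:law}). By the main
theorem of~\cite{BGM24}, the enumeration becomes an identity between
quasi-polynomials. This identity survives a degeneration that turns the
quasi-polynomials into Weil--Petersson volumes. It is essential here
that~\cite{BGM24} also interprets their values at zero.

Several ingredients have antecedents. Cutting a map along an extremal
shortest cycle is the idea behind the trumpet
decomposition~\cite{BG14,BGM22,BGM24}. Orthogonal polynomials are a
classical tool for counting maps~\cite{BIZ80}, and were related to planar
distances in~\cite{BG12}. Homologically tight maps without inner faces are
the oriented ribbon graphs of~\cite{Bar21,Yak23}. Other degenerations of
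discrete volumes to Weil--Petersson volumes appear in~\cite{DN25,GMM25}.

\subsection{Basic definitions}

\paragraph{Combinatorial notions.}
A \emph{map} is a closed oriented surface obtained by gluing the sides of
finitely many polygons, its \emph{faces}, in pairs. It need not be
connected. Some faces are labelled and rooted, and are called
\emph{boundaries}. The other faces are \emph{inner}. The length of a
boundary is its degree.

For a finite sequence $\mu$ we write $|\mu|$ for its sum. For integer
partitions we use the power sums $p_\mu$, the Schur functions $s_\lambda$
and the characters $\chi^\lambda_\mu$, so that
$p_\mu=\sum_\lambda\chi^\lambda_\mu s_\lambda$. The Hall scalar product is
$(p_\mu,p_\nu)=\mathsf z_\mu\delta_{\mu\nu}$, and
$p_k^\perp=k\,\partial/\partial p_k$ is adjoint to multiplication by $p_k$.
We set $\Sh(x)=\frac{\sinh(x/2)}{x/2}$.

A pair $(g,n)$ is \emph{stable} if $2g-2+n>0$. A \emph{stable graph} of type
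$(g,n)$ is a connected graph with $n$ labelled legs. Each vertex $v$ carries
a genus $g_v$ such that $(g_v,n_v)$ is stable, where $n_v$ is its valency,
and $\sum_v(2g_v-2+n_v)=2g-2+n$. There are finitely many stable graphs of
each type.

\paragraph{Generating functions.}
Each vertex has weight $t$, each inner face of degree $i$ has weight $t_i$,
and we divide by the number of automorphisms. Let $F^{(g)}_{L_1,\ldots,L_n}$
count connected maps of genus $g$ with boundaries of lengths
$L_1,\ldots,L_n$, and let $F^{(g)}$ count those without boundary. When all
topologies are counted together, a component of genus $g$ with $n$
boundaries has the extra weight $\hbar^{2g-2+n}$. We set
\begin{equation}\label{eq:r}
  F(t)=\sum_{g\geq0}\hbar^{2g-2}F^{(g)},\qquad
  r(t)=t\exp\big(F(t+\hbar)-2F(t)+F(t-\hbar)\big).
\end{equation}

Let $R=F^{(0)}_{1,1}$ and $S=\partial_tF^{(0)}_1$. The Zhukovsky
transformation is $x(z)=S+R^{1/2}(z+z^{-1})$. Denote by
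$R^{|\ell|/2}\tau^{(g)}_\ell$ the series of connected maps of genus $g$ with
unrooted tight boundaries of lengths $\ell=(\ell_1,\ldots,\ell_n)$. We use
the following results of~\cite[Sections~2--4]{BGM24}.
\begin{itemize}
\item[(T1)] For $n\geq1$ and $(g,n)\neq(0,1)$,
  \[
    F^{(g)}_{L_1,\ldots,L_n}=\sum_{\ell_1,\ldots,\ell_n\geq1}
    \tau^{(g)}_\ell\prod_{i=1}^n\ell_i\,[z^{\ell_i}]x(z)^{L_i}.
  \]
  Moreover $\tau^{(0)}_{\ell_1,\ell_2}=\delta_{\ell_1\ell_2}/\ell_1$ and
  $\partial_t^2F^{(0)}=\log(R/t)$.
\item[(T2)] For stable $(g,n)$ with $n\geq1$, there is a function
  $\TT^{(g)}_n$ on $\Z^n$ which, on each parity class, is a polynomial of
  degree at most $3g-3+n$ in $\ell_1^2,\ldots,\ell_n^2$, such that
  \[
    \TT^{(g)}_n(\ell)=\tau^{(g)}_\ell\quad(\ell_i\geq1),\qquad
    \TT^{(g)}_n(0)=\partial_t^nF^{(g)}+\chi(\M_{g,n})\,t^{2-2g-n}.
  \]
  Here $\chi(\M_{0,3})=1$, $\chi(\M_{g,2})=\frac{2g-1}{2g}B_{2g}$ for
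  $g\geq1$ with $B_{2g}$ a Bernoulli number, and
  $\chi(\M_{g,n+1})=(2-2g-n)\chi(\M_{g,n})$.
\item[(T3)] For stable $(g,n)$, the forms
  $\omega^{(g)}_n=\sum_\ell\tau^{(g)}_\ell\prod_i\ell_iz_i^{-\ell_i-1}dz_i$
  are those computed by the topological recursion for maps~\cite{Eyn16},
  which is recalled in~\eqref{eq:TR}.
\end{itemize}

\paragraph{Hyperbolic notions.}
We denote by $\M_{g,n}(\ell)$ the moduli space of hyperbolic surfaces with
labelled geodesic boundaries of lengths $\ell$, and by $dX$ its
Weil--Petersson measure. Volumes are taken in the orbifold sense, so that
$V_{1,1}=\pi^2/12$. A \emph{multigeodesic} is a set of disjoint simple closed
geodesics in the interior of a surface. Its topological type is a stable
graph $\Gamma$, with one vertex for each complementary piece. We use
Mirzakhani's integration formula~\cite[Sections~7--8]{Mir07} in the
following form. If $f\geq0$ is a measurable function of the lengths $\ell_e$
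and of the pieces $X_v$, then
\begin{equation}\label{eq:mirz}
  \int\sum_{\text{multigeodesics of type }\Gamma}f\;dX
  =\frac1{|\Aut\Gamma|}\int f\,\prod_e\ell_e\,d\ell_e\prod_vdX_v .
\end{equation}
The same holds when $\Gamma$ carries colours, labels or orientations, which
automorphisms must then preserve.

\subsection{Outline}

Section~\ref{sec:cut} decomposes maps along minimal cuts and enumerates the
homologically tight ones. Section~\ref{sec:rec} restates the result as an
identity between the quasi-polynomials $\TT^{(g)}_n$.
Section~\ref{sec:hyp} transfers this identity to hyperbolic surfaces and
proves Theorem~\ref{thm:vol}. Section~\ref{sec:stable} proves
Theorem~\ref{thm:siegel} and its corollaries. Open questions are collected
in Section~\ref{sec:concl}.

\section{The cut decomposition of maps}\label{sec:cut}

\subsection{The decomposition theorem}

Let $\mu,\nu$ be partitions. A \emph{$(\mu,\nu)$-map} is a map with two
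families of boundaries, the \emph{entrances} of lengths $\mu_i$ and the
\emph{exits} of lengths $\nu_j$, in which every component contains a
boundary. Let $G_{\mu\nu}$ be their generating function. A \emph{cut} is a
set $Y$ of faces that contains all entrances and no exit. Its \emph{size}
$|\partial Y|$ is the number of edges with exactly one side in $Y$.

The minimal size of a cut is the \emph{width} of the map. It is the least
length of a cycle homologous to the sum of the entrances, and it is at most
$\min(|\mu|,|\nu|)$. The map is \emph{homologically tight} if its width
equals both $|\mu|$ and $|\nu|$. Let $K_{\mu\nu}$ count these maps.

The size is submodular:
\begin{equation}\label{eq:submod}
  |\partial(Y\cap Z)|+|\partial(Y\cup Z)|\leq|\partial Y|+|\partial Z|.
\end{equation}
This has the following standard consequence.

\begin{lem}\label{lem:local}
  Minimal cuts are closed under union and intersection. A cut $Y$ is minimal
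  if and only if $|\partial Z|\geq|\partial Y|$ for all cuts $Z\subset Y$
  and all cuts $Z\supset Y$. It is the smallest minimal cut if and only if,
  in addition, the inequality is strict for $Z\subsetneq Y$.
\end{lem}

\begin{proof}
  If $Y$ and $Z$ are minimal, both terms on the left of~\eqref{eq:submod}
  must equal the width. If $Y$ satisfies the stated condition and $Z$ is
  arbitrary, both terms are at least $|\partial Y|$, so
  $|\partial Z|\geq|\partial Y|$. The last assertion follows from the first.
\end{proof}

A \emph{horn} is a $(\mu,\rho)$-map with the following two properties. Each
vertex is incident to at most one corner of an exit. The cut made of all
faces but the exits has size $|\rho|$, and every other cut is strictly
larger. Horns may have any topology. In their weight, we omit the vertices
incident to exits.

\begin{thm}[Cut decomposition]\label{thm:cut}
  Every $(\mu,\nu)$-map of width $c$ is obtained by gluing the exits of a
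  $(\mu,\rho)$-horn to the entrances of a $(\rho,\nu)$-map of width $c$, for
  some partition $\rho$ of $c$. The two pieces are unique up to the
  $\mathsf z_\rho$ ways of labelling and rooting the glued boundaries.
  Conversely, every such gluing has width $c$, and the weights multiply.
\end{thm}

\begin{proof}
  Let $Y$ be any cut of a $(\mu,\nu)$-map $M$. Glue the faces of $Y$ along
  the edges having both sides in $Y$. We get a surface $\Sigma$ whose
  $|\partial Y|$ free sides form disjoint circles. Call $\rho$ the partition
  formed by their lengths. Capping the circles by exits gives a
  $(\mu,\rho)$-map $M'$, in which each vertex meets at most one corner of an
  exit. Replacing $\Sigma$ in $M$ by one entrance for each circle gives a
  $(\rho,\nu)$-map $M''$. No edge has exits on both sides in $M'$, or
  entrances on both sides in $M''$.

  Gluing inverts this construction. Each vertex of $M'$ on an exit replaces
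  one corner of an entrance of $M''$. Hence the vertices of $M$ are those of
  $M''$ and those of $M'$ not on an exit. The Euler characteristics of the
  bordered surfaces add up, so the weights multiply.

  The cuts of $M'$ are the cuts of $M$ contained in $Y$, and the cuts of
  $M''$ are those containing $Y$, with the same sizes. By
  Lemma~\ref{lem:local}, $Y$ is the smallest minimal cut of $M$ exactly when
  $M'$ is a horn and $M''$ has width $|\rho|$.
\end{proof}

\subsection{Enumerative consequences}

We split matrices indexed by partitions into blocks according to size. An
\emph{LU factorization} is a product $\mathsf{LU}$, where $\mathsf L$ is
block lower triangular with identity diagonal blocks and $\mathsf U$ is
block upper triangular. If $\mathsf{LU}=\mathsf L'\mathsf U'$ are two such
factorizations and $\mathsf U$ is invertible, they coincide. Indeed
$\mathsf L'^{-1}\mathsf L=\mathsf U'\mathsf U^{-1}$ must be the identity.

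Let $\mathsf z_\rho\mathsf L_{\mu\rho}$ count $(\mu,\rho)$-horns, and let
$\mathsf U_{\rho\nu}$ count $(\rho,\nu)$-maps of width $|\rho|$.
Theorem~\ref{thm:cut} reads
\begin{equation}\label{eq:LU}
  G_{\mu\nu}=\sum_\rho\mathsf L_{\mu\rho}\mathsf U_{\rho\nu}.
\end{equation}
This is an LU factorization. The triangularity comes from the upper bound on
the width. In a horn with $|\mu|=|\rho|$, the entrances alone form a cut of
size at most $|\rho|$. So there is no inner face and each entrance is glued
directly to one exit, which gives $\mathsf L_{\mu\rho}=\delta_{\mu\rho}$. The
diagonal blocks of $\mathsf U$ are the series $K_{\mu\nu}$.

\begin{thm}\label{thm:schur}
  For partitions $\mu,\nu$ of the same integer $c$, the generating function
  of homologically tight $(\mu,\nu)$-maps is
  \begin{equation}\label{eq:schur}
    K_{\mu\nu}=\sum_{\lambda\vdash c}\chi^\lambda_\mu\chi^\lambda_\nu
    \prod_{(i,j)\in\lambda}r\big(t+(j-i)\hbar\big).
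  \end{equation}
\end{thm}

\begin{proof}
  The substitution $t\to t/\hbar$, $t_i\to\hbar^{i/2-1}t_i$, followed by
  multiplication by $\hbar^c$, restores $\hbar$ on both sides. So we take
  $\hbar=1$. The coefficient of each monomial in the $t_i$ is a polynomial
  in $t$. We may thus take $t=N$ to be a large integer, and keep only
  partitions of size at most $N$.

  Let $dm(x)=\exp(-x^2/2+\sum_it_ix^i/i)\,dx$, expanded formally in the
  $t_i$. By Wick's theorem~\cite{BIZ80}, $G_{\mu\nu}=\langle p_\mu
  p_\nu\rangle$, where
  \[
    \langle f\rangle=\frac1{Z_N}\int_{\R^N}f(x_1,\ldots,x_N)\,
    \Delta(x)^2\prod_idm(x_i).
  \]
  Here $\Delta$ is the Vandermonde determinant, and the normalization $Z_N$
  is $e^{F(N)}$ times its value at $t_i=0$. Let $P_k$ be the monic
  orthogonal polynomials of $dm$, and let $\eta_k=\int P_k^2\,dm$. Then
  $Z_N=N!\,\eta_0\cdots\eta_{N-1}$, so $\eta_k/\eta_{k-1}=r(k)$
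  by~\eqref{eq:r}.

  The symmetric polynomial
  $\Psi_\lambda=\det\big(P_{\lambda_i+N-i}(x_j)\big)/\Delta(x)$ equals
  $s_\lambda$ plus terms of lower degree. Expanding the determinants shows
  that the $\Psi_\lambda$ are orthogonal, with
  \[
    r_\lambda:=\langle\Psi_\lambda^2\rangle
    =\prod_i\frac{\eta_{\lambda_i+N-i}}{\eta_{N-i}}
    =\prod_{(i,j)\in\lambda}r(N+j-i).
  \]
  Write $p_\mu=\sum_\lambda C_{\mu\lambda}\Psi_\lambda$. The matrix $C$ is
  block lower triangular, and its block diagonal part is
  $C_0=(\chi^\lambda_\mu)$. Therefore
  \[
    G=(CC_0^{-1})\,\big(C_0\operatorname{diag}(r_\lambda)\,C^{\mathsf T}\big)
  \]
  is an LU factorization with invertible second factor. It coincides
  with~\eqref{eq:LU}, and comparing diagonal blocks gives~\eqref{eq:schur}.
\end{proof}

For $c=1$, formula~\eqref{eq:schur} is the classical Toda equation. For
$\mu=(2)$ and $\nu=(1,1)$, its leading term is $2\hbar R\,\partial_tR$, in
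agreement with the count of tight pairs of pants in~\cite{BGM24}.

The same proof gives the distribution of the width. Let $Q$ be the
tridiagonal matrix indexed by $\Z$ with entries
\[
  Q_{k,k+1}=1,\qquad Q_{k,k}=\sigma(t+k\hbar),\qquad Q_{k,k-1}=r(t+k\hbar),
\]
where $\sigma(t)=\hbar\,\partial_{t_1}(F(t+\hbar)-F(t))$.

\begin{cor}\label{cor:law}
  The maps of width $c\geq1$ with one entrance of length $L$ and one exit of
  length $L'$ have generating function
  $\sum_{k=-c}^{-1}(Q^L)_{k,k+c}\,(Q^{L'})_{k+c,k}$.
\end{cor}

\begin{proof}
  Keep the previous notation. Since the two factorizations agree, the terms
  $|\rho|=c$ of~\eqref{eq:LU} add up to
  $\sum_{\lambda\vdash c}C_{\mu\lambda}r_\lambda C_{\nu\lambda}$. We have
  $xP_{N+k}=\sum_lQ_{kl}P_{N+l}$, because
  $\sigma(k)=\partial_{t_1}\log\eta_k$. Multiplying $\Delta=\det(P_{N-i}(x_j))$
  by $p_L$ acts on one row at a time. Hence $C_{(L)\lambda}=\pm(Q^L)_{k,k+c}$
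  if $\Psi_\lambda$ arises from replacing $P_{N+k}$ by $P_{N+k+c}$ with
  $k<0\leq k+c$, and it vanishes for the other $\lambda\vdash c$. The sign
  does not depend on $L$. Finally $r_\lambda=\eta_{N+k+c}/\eta_{N+k}$, so
  $r_\lambda(Q^{L'})_{k,k+c}=(Q^{L'})_{k+c,k}$.
\end{proof}

At $\hbar=0$, the matrix $Q$ acts as multiplication by $z+S+R/z$. It is thus
the version of the Zhukovsky transformation that accounts for horns of all
genera.

\section{A recursion relation for the quasi-polynomials}\label{sec:rec}

\subsection{The cut recursion}

We now write the LU factorization in terms of connected quantities. In this
section $\mu$ and $\nu$ are finite sequences of positive integers, with
$n\geq1$ entries in total.

A \emph{cut graph} is a stable graph whose vertices are coloured \emph{left}
or \emph{right}, every edge joining a left vertex to a right vertex. Its
legs carry the entries of $\mu$ and $\nu$, and may be attached to vertices
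of either colour. Given lengths $\ell_e$ on the edges, we write
$\mu_v,\nu_v,\ell_v$ for the lengths of the legs and edges at $v$.

For stable $(g,n)$, we define $h^+_g(\mu;\nu)$ and $h_g(\mu;\nu)$ by the
conditions
\[
  h^+_g(\mu;\nu)=0\ \text{ unless }|\mu|>|\nu|,\qquad
  h_g(\mu;\nu)=0\ \text{ unless }|\mu|\geq|\nu|,
\]
together with the relation
\begin{equation}\label{eq:rec}
  \TT^{(g)}_n(\mu,\nu)=\sum_\Gamma\frac1{|\Aut\Gamma|}
  \sum_{\ell_e\geq1}\prod_e\ell_e
  \prod_{v\text{ left}}h^+_{g_v}(\mu_v;\nu_v,\ell_v)
  \prod_{v\text{ right}}h_{g_v}(\nu_v;\mu_v,\ell_v),
\end{equation}
where $\Gamma$ runs over cut graphs of type $(g,n)$.

This is a recursion on $2g-2+n$. The two graphs with one vertex contribute
$h^+_g(\mu;\nu)+h_g(\nu;\mu)$, and exactly one of these terms is allowed to
be nonzero. In every other graph, all vertices have a smaller value of
$2g_v-2+n_v$. The sums are finite since $\ell_e\leq|\mu|$. Each value of
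$h^+$ and $h$ is therefore a polynomial, with rational coefficients, in
values of the functions $\TT$.

\subsection{Solution in the balanced case}

For stable $(g,n)$ we set
\begin{equation}\label{eq:w}
  w_g(\ell_1,\ldots,\ell_n)=\sum_{k_1+\cdots+k_n\leq g}
  \TT^{(g-|k|)}_{n+2|k|}(0)\prod_{i=1}^n\frac{(\ell_i/2)^{2k_i}}{(2k_i+1)!}.
\end{equation}
Consider a stable graph with acyclically oriented edges, in which the legs
of $\mu$ are incoming and those of $\nu$ are outgoing. Positive integer edge
lengths are \emph{balanced} if, at each vertex, the incoming and outgoing
lengths have the same sum. This forces $\ell_e\leq|\mu|$.

\begin{prop}\label{prop:balanced}
  If $|\mu|=|\nu|$, then
  \begin{equation}\label{eq:balanced}
    h_g(\mu;\nu)=w_g(\mu,\nu)+\sum_\Gamma\kappa_\Gamma
    \sum_{(\ell_e)\text{ balanced}}\ \prod_e\ell_e
    \prod_vw_{g_v}(\mu_v,\nu_v,\ell_v).
  \end{equation}
  Here $\Gamma$ runs over acyclically oriented stable graphs of type $(g,n)$
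  with at least two vertices, and $\kappa_\Gamma$ is a rational number that
  depends only on $\Gamma$.
\end{prop}

\begin{proof}
  Given a family $f=(f_g)$, put
  \[
    \Exp(f)_{\mu\nu}=\prod_i\mu_i\prod_j\nu_j\ \sum_\pi\prod_{b\in\pi}
    \sum_g\hbar^{2g-2+\#b}f_g(\mu_b;\nu_b),
  \]
  where $\pi$ runs over the set partitions of the entries of $\mu$ and
  $\nu$. The matrix $\Exp(f)$ determines $f$. We compute the diagonal blocks
  of one LU factorization in two ways.

  \emph{Step 1: changing the basis.} Let $\langle\cdot\rangle$ be the linear
  form with $\langle p_\mu p_\nu\rangle=G_{\mu\nu}$. The joint cumulants of
  the $p_L$ are the series $\sum_g\hbar^{2g-2+n}F^{(g)}_{L_1,\ldots,L_n}$.
  Define $q_1,q_2,\ldots$ by the triangular system
  \[
    p_L=\hbar^{-1}F^{(0)}_L+\sum_{\ell=1}^Lq_\ell\,[z^\ell]x(z)^L .
  \]
  By (T1) and multilinearity of cumulants,
  $\langle q_\mu q_\nu\rangle=\Exp(\tau)_{\mu\nu}$, where the term
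  $(g,n)=(0,1)$ of $\tau$ is set to zero. Now $q_\mu$ equals
  $R^{-|\mu|/2}p_\mu$ plus terms of lower degree. So~\eqref{eq:LU} yields an
  LU factorization of $\Exp(\tau)$ with diagonal blocks
  $R^{-|\mu|}K_{\mu\nu}$. These are invertible by Theorem~\ref{thm:schur}.

  \emph{Step 2: a second factorization.} Extend $h^+$ and $h$ by the
  cylinder terms
  \[
    f_0(\ell;\ell')=f_0(\ell,\ell';\varnothing)=\delta_{\ell\ell'}/\ell
    \qquad(f=h^+\text{ or }h),
  \]
  all other unstable terms being zero. We claim that
  \begin{equation}\label{eq:LU2}
    \Exp(\tau)_{\mu\nu}
    =\sum_\rho\mathsf z_\rho^{-1}\Exp(h^+)_{\mu\rho}\Exp(h)_{\nu\rho}.
  \end{equation}
  The right-hand side is a sum over possibly disconnected bipartite graphs.
  Their vertices are the blocks of the two set partitions, and their edges
  are the parts of $\rho$, an edge of length $\ell$ having weight $\ell$. A
  cylinder $f_0(\ell;\ell')$ cancels the weight of its edge and moves its
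  leg to the other end of that edge. After this simplification, each
  component is either a cut graph or a single cylinder joining two legs.
  So~\eqref{eq:LU2} follows from~\eqref{eq:rec} and the value of
  $\tau^{(0)}_{\ell,\ell'}$.

  By the vanishing conditions on $h^+$ and $h$, \eqref{eq:LU2} is an LU
  factorization. Comparing with Step 1, and using the symmetry of $K$,
  \begin{equation}\label{eq:diag}
    \Exp(h)_{\mu\nu}=R^{-|\mu|}K_{\mu\nu}\qquad\text{for }|\mu|=|\nu|.
  \end{equation}
  Only blocks with $|\mu_b|=|\nu_b|$ contribute to the left-hand side.

  \emph{Step 3: the logarithm of $K$.} By Theorem~\ref{thm:schur}, the
  right-hand side of~\eqref{eq:diag} is $(p_\mu,e^Wp_\nu)$, where $W$ is the
  operator with eigenvalue
  $\sum_{(i,j)\in\lambda}\log\big(r(t+(j-i)\hbar)/R\big)$ on $s_\lambda$. Put
  $D=\hbar\partial_t$ and
  \[
    u=\sum_{g\geq0}\hbar^{2g}u_g,\qquad u_0=\log R,\qquad
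    u_g=\TT^{(g)}_2(0)\quad(g\geq1).
  \]
  By (T1) and (T2), $\partial_t^ku_g=\TT^{(g)}_{k+2}(0)$ for
  $(g,k)\neq(0,0)$. The Taylor expansion of $\Sh^{-2}$ gives
  \[
    \Sh(D)^{-2}\log t=\log t+\sum_{g\geq1}\chi(\M_{g,2})(\hbar/t)^{2g}.
  \]
  Hence~\eqref{eq:r} is equivalent to $\log r=\Sh(D)^2u$.

  We now use the vertex operator identity of Lascoux and Thibon~\cite{LT04}.
  For a formal variable $D$, the operator
  \[
    \sum_{a,b\geq1}\frac{D^{a+b-2}}{a!\,b!}
    \sum_{\substack{\alpha\in\Z_{>0}^a,\ \beta\in\Z_{>0}^b\\|\alpha|=|\beta|}}
    \prod_i\Sh(\alpha_iD)\prod_j\Sh(\beta_jD)\ p_\alpha\,p_\beta^\perp
  \]
  has eigenvalue $\Sh(D)^2\sum_{(i,j)\in\lambda}e^{(j-i)D}$ on $s_\lambda$.
  Apply both sides to $u$. The term of order $\hbar^0$ is $|\lambda|\log R$.
  Removing it leaves
  \[
    W=\sum_{\substack{a,b\geq1,\ g\geq0\\(g,a+b)\text{ stable}}}
    \frac{\hbar^{2g-2+a+b}}{a!\,b!}\sum_{|\alpha|=|\beta|}
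    w_g(\alpha,\beta)\,p_\alpha\,p_\beta^\perp .
  \]

  Finally, expand $(p_\mu,e^Wp_\nu)$ using
  $[p_k^\perp,p_l]=k\,\delta_{kl}$. Each factor $W$ gives a balanced vertex.
  Each contraction between two factors gives an edge of weight $\ell_e$,
  oriented according to their order. The result is $\Exp(f)_{\mu\nu}$, where
  $f$ consists of the cylinder $f_0(\ell;\ell')$ and of the connected
  graphs. The graph with one vertex contributes $w_g(\mu,\nu)$. Comparing
  with~\eqref{eq:diag} gives~\eqref{eq:balanced}.
\end{proof}

\section{From maps to hyperbolic surfaces}\label{sec:hyp}

\subsection{A transfer principle}

\begin{prop}\label{prop:transfer}
  There are real polynomials $\TT^{(g)}_{n,\eps}$ of degree at most
  $6g-6+2n$, for $\eps>0$ and stable $(g,n)$ with $n\geq1$, with the
  following properties.
  \begin{itemize}
  \item[(a)] Every polynomial relation with rational coefficients between
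    values of the $\TT^{(g)}_n$ also holds between the corresponding values
    of the $\TT^{(g)}_{n,\eps}$.
  \item[(b)] As $\eps\to0$, the polynomial
    $\eps^{-n}\,\TT^{(g)}_{n,\eps}(\ell/\eps)$ converges coefficientwise to
    $V_{g,n}(\ell)$.
  \end{itemize}
\end{prop}

\begin{proof}
  Keep only the face weights $t_3,\ldots,t_{d+1}$. The recursion in (T3)
  is~\cite[Chapter~3]{Eyn16}
  \begin{multline}\label{eq:TR}
    \omega^{(g)}_{n+1}(z_0,J)=\sum_{a=\pm1}\Res_{z=a}
    \frac{\int_{1/z}^z\omega^{(0)}_2(z_0,\cdot)}{2\,\Omega(z)}
    \bigg(\omega^{(g-1)}_{n+2}(z,1/z,J)\\
    +\sum_{\substack{g_1+g_2=g\\J_1\sqcup J_2=J}}
    \omega^{(g_1)}_{\#J_1+1}(z,J_1)\,\omega^{(g_2)}_{\#J_2+1}(1/z,J_2)\bigg),
  \end{multline}
  with $\omega^{(0)}_1=0$, $\omega^{(0)}_2=dz_1dz_2/(z_1-z_2)^2$ and
  \[
    \Omega(z)=-(z-z^{-1})\sum_{k=1}^dv_k(z^k-z^{-k})\frac{dz}z .
  \]
  The coefficients are $v_1=t$ and
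  $v_k=-R^{1/2}\sum_it_i[z^k]x(z)^{i-1}$ for $k\geq2$.

  Write $\Omega(\pm e^\xi)=\sum_{j\geq1}\Omega_{\pm,j}\,\xi^{2j}d\xi$.
  By~\eqref{eq:TR}, each stable $\omega^{(g)}_n$ is rational with poles only
  at $z_i=\pm1$. Its partial fraction coefficients, and hence the
  coefficients of $\TT^{(g)}_n$, are polynomials with rational coefficients
  in
  \begin{equation}\label{eq:params}
    \Omega_{\pm,1}^{-1},\quad\Omega_{\pm,2},\quad\Omega_{\pm,3},\quad\ldots
  \end{equation}
  These polynomials do not depend on $d$.

  Any finite number of the quantities~\eqref{eq:params} are algebraically
  independent once $d$ is large. Indeed, to first order in the face weights
  and for $k\geq2$, $v_k$ equals $-t^{(k+1)/2}t_{k+1}$ plus a combination of
  the $t_i$ with $i>k+1$. So $v_1,\ldots,v_d$ are algebraically independent.
  Thus $\Omega=-(z-z^{-1})^2P(z+z^{-1})\,dz/z$, where $P$ is a generic
  polynomial of degree $d-1$. The $\Omega_{\pm,j}$ are related to the Taylor
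  coefficients of $P$ at $\pm2$ by an invertible triangular system, and the
  claim follows by Hermite interpolation.

  Consequently, a relation as in (a) holds identically in the
  variables~\eqref{eq:params}, and so do the evenness and the degree bound
  in (T2). We may give these variables any real values. Set
  $\Omega_{-,1}^{-1}=0$. This removes the residue at $-1$, hence the poles
  at $-1$ and the dependence on parities. At $+1$, choose the values for
  which
  \[
    \Omega(e^{\eps\xi})=-\frac{\xi\sin(2\pi\xi)}\pi\,d\xi .
  \]
  This defines polynomials $\TT^{(g)}_{n,\eps}$ satisfying (a).

  In the coordinates $z_i=e^{\eps\xi_i}$, the involution is $\xi\mapsto-\xi$,
  and $\eps$ enters~\eqref{eq:TR} only through
  \[
    \omega^{(0)}_2=\frac{d\xi_1d\xi_2}
    {(\xi_1-\xi_2)^2\,\Sh(\eps(\xi_1-\xi_2))^2}.
  \]
  Write the residue as an integral over a small circle. By induction, each
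  stable $\omega^{(g)}_n$ converges as $\eps\to0$, locally uniformly for
  $\xi_i\neq0$, to the solution of the same recursion with
  $\omega^{(0)}_2=d\xi_1d\xi_2/(\xi_1-\xi_2)^2$. Eynard and
  Orantin~\cite{EO07} proved that this solution is
  \[
    \bigg(\int_{\R_+^n}V_{g,n}(\ell)\prod_i\ell_ie^{-\xi_i\ell_i}d\ell_i\bigg)
    \prod_id\xi_i .
  \]
  The polar part at $\xi=0$ of
  $\eps\sum_{\ell\geq1}\ell^{2k+1}e^{-\eps\xi\ell}$ is
  $\eps^{-2k-1}\int_0^\infty\ell^{2k+1}e^{-\xi\ell}d\ell$. Comparing polar
  parts in all variables gives (b).
\end{proof}

\subsection{The cut decomposition of hyperbolic surfaces}

Let $X$ be a compact hyperbolic surface, possibly with geodesic boundary. A
\emph{cycle} is an integral $1$-cycle made of geodesic segments. Its length
$\len$ counts each segment with the absolute value of its multiplicity. Two
cycles are homologous when they differ by $\partial\phi$, where $\phi$ is an
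integer valued function, constant on the cells of a finite geodesic
subdivision. A cycle is \emph{minimizing} if it has least length in its
class.

We recall why every class contains a minimizing cycle, and why every
minimizing cycle is a combination of disjoint simple closed geodesics,
possibly on the boundary (see also~\cite{MR95,Mas97}). A cycle splits into
closed curves, and each of them can be shortened unless it is a closed
geodesic. There are finitely many closed geodesics below any given length,
so the minimum is attained. At a crossing, reconnecting the strands
according to their orientations preserves the class and creates corners,
which can be shortened.

Now let $X\in\M_{g,n}(\mu,\nu)$ have entrances of lengths $\mu$ and exits of
lengths $\nu$. Orient the entrances with $X$ on their right, and the exits
with $X$ on their left. The two sums $\partial_{\mathrm{in}}$ and
$\partial_{\mathrm{out}}$ are then homologous. Let $H_g(\mu;\nu)$ be the
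volume of the set of $X$ on which $\partial_{\mathrm{out}}$ is minimizing.
It vanishes unless $|\mu|\geq|\nu|$. Put
$H^+_g(\mu;\nu)=H_g(\mu;\nu)\mathbf 1_{|\mu|>|\nu|}$.

\begin{prop}\label{prop:hyprec}
  For all positive real lengths,
  \begin{equation}\label{eq:hyprec}
    V_{g,n}(\mu,\nu)=\sum_\Gamma\frac1{|\Aut\Gamma|}\int
    \prod_e\ell_e\,d\ell_e
    \prod_{v\text{ left}}H^+_{g_v}(\mu_v;\nu_v,\ell_v)
    \prod_{v\text{ right}}H_{g_v}(\nu_v;\mu_v,\ell_v),
  \end{equation}
  where $\Gamma$ runs over cut graphs of type $(g,n)$.
\end{prop}

\begin{proof}
  Extend $\phi$ by the value $1$ beyond the entrances and $0$ beyond the
  exits. The length of $\partial_{\mathrm{in}}+\partial\phi$ is then the
  integral of the absolute value of the jumps of $\phi$. If $\phi$ takes a
  value outside $\{0,1\}$, truncating it strictly decreases this length. So
  the minimizing cycles come from indicator functions of regions $Y$. We
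  call such a region a cut, and denote by $|\partial Y|$ the length of
  $\partial_{\mathrm{in}}+\partial\mathbf 1_Y$. In particular
  $|\partial\varnothing|=|\mu|$ and $|\partial X|=|\nu|$.
  Inequality~\eqref{eq:submod} holds, hence so does Lemma~\ref{lem:local}.

  The frontier of a minimal cut in the interior of $X$ is a multigeodesic.
  Take any cut $Y$ with such a frontier, and colour the complementary pieces
  left if they lie in $Y$, right otherwise. We obtain a cut graph. By
  Lemma~\ref{lem:local}, $Y$ is minimal if and only if it cannot be improved
  inside any single piece. For a left piece, this says that its boundaries
  of lengths $(\nu_v,\ell_v)$ form a minimizing cycle of that piece. For a
  right piece, it says the same of its boundaries of lengths
  $(\mu_v,\ell_v)$.

  Suppose that $X$ has two minimal cuts. Their intersection and union are
  minimal cuts $Y\subsetneq Y'$, whose frontiers cannot cross. Unless
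  $(Y,Y')=(\varnothing,X)$, these frontiers differ, because $X$ is
  connected. Then $|\partial Y|=|\partial Y'|$ is a nontrivial affine
  relation between the lengths of the components of a multigeodesic. Such
  lengths are part of a system of Fenchel--Nielsen coordinates, and there
  are countably many such relations. So this happens only on a null set.

  Almost every $X$ thus has exactly one minimal cut, provided that we
  discard the cut $Y=X$ when $|\mu|=|\nu|$. Now apply~\eqref{eq:mirz} to
  each cut graph. Using $H^+$ instead of $H$ at left vertices performs this
  discarding in the graph with one vertex. In the other graphs it changes
  the integrand only on a null set.
\end{proof}

\subsection{The volume of homologically tight surfaces}

\begin{proof}[Proof of Theorem~\ref{thm:vol}]
  Define $h^+_{g,\eps}$, $h_{g,\eps}$ and $w_{g,\eps}$ from the polynomials
  $\TT^{(g)}_{n,\eps}$ by~\eqref{eq:rec} and~\eqref{eq:w}. We prove the
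  following statements, as $\eps\to0$, by induction on $2g-2+n$.
  \begin{itemize}
  \item[(i)] The functions $\eps^{-n}h^+_{g,\eps}$ and $\eps^{-n}h_{g,\eps}$
    stay bounded when their arguments are $O(1/\eps)$.
  \item[(ii)] Let $\eps\mu^\eps\to\mu$ and $\eps\nu^\eps\to\nu$, with
    positive limits. If $|\mu^\eps|\geq|\nu^\eps|$, then
    $\eps^{-n}h_{g,\eps}(\mu^\eps;\nu^\eps)\to H_g(\mu;\nu)$. If
    $|\mu|>|\nu|$, the same holds for $h^+_{g,\eps}$.
  \end{itemize}
  Multiply~\eqref{eq:rec} by $\eps^{-n}$. The left-hand side is bounded and
  converges to that of~\eqref{eq:hyprec}, by
  Proposition~\ref{prop:transfer}(b). Consider a graph with $E\geq1$ edges.
  Since $\sum_vn_v=n+2E$, its contribution is a Riemann sum of mesh $\eps$
  for the corresponding integral in~\eqref{eq:hyprec}. View it as the
  integral of a step function on a bounded domain. By induction this
  function is bounded, and it converges outside the hyperplanes where the
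  two groups of arguments at some vertex have equal sums. These hyperplanes
  are null sets, since every vertex has an edge. Dominated convergence
  applies.

  The contribution of the graphs with one vertex is therefore bounded and
  converges to its counterpart in~\eqref{eq:hyprec}. This proves (i) and
  (ii) for $h^+$. Exchanging the roles of $\mu$ and $\nu$ proves them for
  $h$.

  Now let $|\mu|=|\nu|$, and choose integer approximations with
  $|\mu^\eps|=|\nu^\eps|$. By Proposition~\ref{prop:transfer}(a),
  identity~\eqref{eq:balanced} holds for $h_{g,\eps}$ and $w_{g,\eps}$. By
  Proposition~\ref{prop:transfer}(b),
  \[
    \TT^{(g-|k|)}_{n+2|k|,\eps}(0)
    =\eps^{n+2|k|}\big(V_{g-|k|,n+2|k|}+o(1)\big).
  \]
  So $w_{g,\eps}$ is $O(\eps^n)$ on arguments of size $O(1/\eps)$, and
  $\eps^{-n}w_{g,\eps}(\mu^\eps,\nu^\eps)$ tends to~\eqref{eq:vol}.

  In a graph of~\eqref{eq:balanced} with $E$ edges, the balanced lengths
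  satisfy at least one nontrivial linear equation. There are thus
  $O(\eps^{1-E})$ terms, each of size $O(\eps^{-E}\eps^{n+2E})$. Their total
  is $O(\eps^{n+1})$, which is negligible. By (ii), $H_g(\mu;\nu)$
  equals~\eqref{eq:vol}.
\end{proof}

\begin{rem}
  The theorem can be tested against known volumes
  through~\eqref{eq:hyprec}. For a sphere with four boundaries and
  $a+b=c+d$, the graphs with an edge contribute
  \[
    \tfrac12\big((a+b)^2+(a-c)^2+(a-d)^2\big)=\tfrac12(a^2+b^2+c^2+d^2).
  \]
  This leaves $H_0(a,b;c,d)=2\pi^2=V_{0,4}$. In genus one,
  $V_{1,2}(\ell,\ell)=\frac{\pi^4}4+\frac{\pi^2\ell^2}6+\frac{\ell^4}{48}$.
  Two pairs of pants glued along two curves contribute $\frac{\ell^4}{48}$,
  which leaves $V_{1,2}+\frac{\ell^2}{12}V_{0,4}$. In genus two, the
  coefficient of $\ell^2$ in $V_{2,2}(\ell,\ell)$ must be
  \[
    \tfrac1{12}V_{1,4}+\tfrac12V_{1,2}^2
    =\big(\tfrac{529}{432}+\tfrac1{32}\big)\pi^8=\tfrac{1085}{864}\pi^8,
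  \]
  which is its known value.
\end{rem}

\section{The stable norm of closed surfaces}\label{sec:stable}

\subsection{Minimizing systems of geodesics}

Let $X\in\M_g$ with $g\geq2$. A \emph{system} is a multigeodesic
$\{\gamma_1,\ldots,\gamma_m\}$, possibly empty, with an orientation of each
component. Cutting along it gives a surface $X'$ in which each $\gamma_i$
yields one entrance and one exit.

\begin{lem}\label{lem:mult}
  For any integers $k_i\geq1$, the cycle $C=\sum_ik_i\gamma_i$ is minimizing
  in $X$ if and only if $\partial_{\mathrm{in}}$ is minimizing in $X'$.
\end{lem}

\begin{proof}
  If a cycle $C'$ of $X'$ is homologous to $\partial_{\mathrm{in}}$ and
  shorter, then $C-\sum_i\gamma_i+C'$ is homologous to $C$ and shorter.

  Conversely, consider a competitor $C+\partial\phi$, and let
  $Y_j=\{\phi\geq j\}$ for $j\in\Z$. We claim that
  \[
    \len(C+\partial\phi)-\len(C)\geq
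    \sum_j\big(|\partial Y_j|-\len(\partial_{\mathrm{in}})\big),
  \]
  with sizes computed in $X'$. Almost all terms vanish, since the entrances
  and exits have the same total length. Compare the two sides on a small
  segment, across which $\phi$ increases by $d$ from right to left. Away
  from the $\gamma_i$, both sides have density $|d|$. On $\gamma_i$, the
  left-hand side has density $|k_i+d|-k_i\geq d$. The term $j$ on the right
  has density $\mathbf 1_{Y_j}(\text{left})-\mathbf 1_{Y_j}(\text{right})$,
  and these add up to $d$. This proves the claim. If
  $\partial_{\mathrm{in}}$ is minimizing, every term on the right is
  nonnegative.
\end{proof}

The condition does not depend on the $k_i$. We call a system
\emph{minimizing} when it holds. In particular
$\|k\gamma\|_X=|k|\,\|\gamma\|_X$.

\begin{lem}\label{lem:generic}
  For almost every $X\in\M_g$, every minimizing system has connected
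  complement, and every class in $H_1(X,\Z)$ contains a unique minimizing
  cycle.
\end{lem}

\begin{proof}
  For almost every $X$, the lengths of the components of each multigeodesic
  are linearly independent over $\Z$. Fix such an $X$.

  Let $C$ be minimizing, and suppose that the complement of its support has
  a component $P$ which is not the only one. Then $\partial\mathbf 1_P$ is a
  nonzero combination of the $\gamma_i$ with coefficients in $\{0,\pm1\}$.
  The two numbers $\len(C\pm\partial\mathbf 1_P)-\len(C)$ are opposite and
  nonzero. One of them is negative, which is a contradiction.

  Let $C$ and $C'$ be minimizing in the class $\gamma$. Since
  $\|2\gamma\|_X=2\|\gamma\|_X$, the cycle $C+C'$ is minimizing and involves
  no cancellation. So $C$ and $C'$ are supported by one system. They have
  the same length, hence $C=C'$.
\end{proof}

\begin{thm}\label{thm:systems}
  For every measurable function $f\geq0$ on $(0,\infty)$,
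  \begin{equation}\label{eq:systems}
    \int_{\M_g}\sum_{\substack{\text{minimizing}\\\text{systems}}}\
    \prod_if(\len\gamma_i)\,dX
    =\sum_{j=0}^gV_{g-j,2j}\,[x^{2j}]
    \exp\bigg(\int_0^\infty f(\ell)\,\frac{2\cosh(x\ell)-2}\ell\,d\ell\bigg),
  \end{equation}
  where the exponent is expanded as a formal series in $x$.
\end{thm}

\begin{proof}
  By Lemma~\ref{lem:generic} we may keep only systems with connected
  complement. Those with $m$ labelled components form one topological type,
  without automorphisms. By Lemma~\ref{lem:mult} and~\eqref{eq:mirz}, the
  left-hand side equals
  \[
    V_{g,0}+\sum_{m=1}^g\frac1{m!}\int_{\R_+^m}H_{g-m}(\ell;\ell)
    \prod_{i=1}^mf(\ell_i)\,\ell_i\,d\ell_i .
  \]
  Since $\Sh(x)^2=\sum_{j\geq1}2x^{2j-2}/(2j)!$, Theorem~\ref{thm:vol} gives
  \[
    H_{g-m}(\ell;\ell)\prod_i\ell_i=\sum_{j_1,\ldots,j_m\geq1}
    V_{g-|j|,2|j|}\prod_i\frac{2\,\ell_i^{2j_i-1}}{(2j_i)!}.
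  \]
  Summing over $m$ yields~\eqref{eq:systems}.
\end{proof}

\subsection{The mean value formula and its consequences}

\begin{proof}[Proof of Theorem~\ref{thm:siegel}]
  Take $f(\ell)=\sum_{k\geq1}e^{-sk\ell}$ with $s>0$. By
  Lemmas~\ref{lem:mult} and~\ref{lem:generic}, the left-hand side
  of~\eqref{eq:systems} is $\int\sum_\gamma e^{-s\|\gamma\|_X}dX$. The
  exponential on the right is
  \[
    \exp\sum_{j\geq1}\frac{\zeta(2j)}j\Big(\frac xs\Big)^{2j}
    =\frac{\pi x/s}{\sin(\pi x/s)}
    =\sum_{j\geq0}(2-4^{1-j})\,\zeta(2j)\Big(\frac xs\Big)^{2j}.
  \]
  The function $s^{-2j}$ is the Laplace transform of the measure that gives
  mass $L^{2j}/(2j)!$ to $[0,L]$. A measure on $[0,\infty)$ is determined by
  its Laplace transform, so~\eqref{eq:siegel} follows.
\end{proof}

Let $B_X\subset H_1(X,\R)$ be the unit ball of the stable norm, with volumes
normalized so that $H_1(X,\Z)$ has covolume $1$. Let $N^{\min}_X(L)$ be the
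number of unoriented simple closed geodesics of length at most $L$ that are
minimizing cycles.

\begin{cor}\label{cor:ball}
  For every $g\geq2$,
  \begin{align}
    \int_{\M_g}\vol(B_X)\,dX
    &=(2-4^{1-g})\,\zeta(2g)\,\frac{V_{0,2g}}{(2g)!},\label{eq:ball}\\
    \int_{\M_g}N^{\min}_X(L)\,dX
    &=\sum_{j=1}^gV_{g-j,2j}\,\frac{L^{2j}}{2j\,(2j)!}.\label{eq:conn}
  \end{align}
  Moreover $\limsup_{L\to\infty}L^{-2g}N^{\min}_X(L)>0$ on a subset of $\M_g$
  of positive measure.
\end{cor}

\begin{proof}
  Let $N_X(L)$ be the integrand of~\eqref{eq:siegel}. Then
  $L^{-2g}N_X(L)\to\vol(B_X)$. The ball $LB_X$ is covered by at most
  $(4L+1)^{2g}$ translates of $\frac12B_X$, and each of them contains at most
  $N_X(1)$ lattice points. Hence $L^{-2g}N_X(L)\leq5^{2g}N_X(1)$ for
  $L\geq1$. This bound is integrable by Theorem~\ref{thm:siegel}, so
  dominated convergence gives~\eqref{eq:ball}.

  Formula~\eqref{eq:conn} is one half of the part of~\eqref{eq:systems} that
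  is linear in $f$, for $f=\mathbf 1_{(0,L]}$. By Lemma~\ref{lem:generic},
  $N^{\min}_X\leq N_X$ almost everywhere. The reverse Fatou lemma then gives
  \[
    \int_{\M_g}\limsup_{L\to\infty}L^{-2g}N^{\min}_X(L)\,dX
    \geq\frac{V_{0,2g}}{2g\,(2g)!}>0.\qedhere
  \]
\end{proof}

\begin{cor}
  Sample a surface $X\in\M_g$ together with a minimizing system of total
  length at most $L$, proportionally to $dX$ times the counting measure. As
  $L\to\infty$, the number of components of the system converges in law to
  the number of cycles of a uniform permutation of $g$ elements.
\end{cor}

\begin{proof}
  For $f(\ell)=ye^{-s\ell}$, the exponential in~\eqref{eq:systems} is
  $(1-x^2/s^2)^{-y}$. So the pairs under consideration, with weight $y$ per
  component, have total mass
  \[
    \sum_{j=0}^gV_{g-j,2j}\,\frac{y(y+1)\cdots(y+j-1)}{j!}\,
    \frac{L^{2j}}{(2j)!}.
  \]
  The term $j=g$ dominates as $L\to\infty$.
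\end{proof}

The last corollary shows that, in large genus, most nonseparating simple
geodesics are minimizing up to lengths far beyond the typical diameter,
which is of order $\log g$~\cite{Mir13}. Let $N^{\mathrm{ns}}_X(L)$ count all
unoriented nonseparating simple closed geodesics of length at most $L$, and
let $\mathbb E$ denote the Weil--Petersson mean on $\M_g$.

\begin{cor}
  If $g\to\infty$ and $0<L=o(\sqrt g)$, then
  \[
    \mathbb E\,N^{\min}_X(L)\sim\mathbb E\,N^{\mathrm{ns}}_X(L)\sim
    I(L):=\int_0^L\frac{\cosh\ell-1}\ell\,d\ell .
  \]
\end{cor}

\begin{proof}
  Choose $J=o(\sqrt g)$ with $J/(L+1)\to\infty$. By the asymptotics of
  $V_{g,n}$ for $n^2=o(g)$ due to Mirzakhani and Zograf~\cite{MZ15},
  $V_{g-j,2j}/V_{g,0}\to1$ uniformly for $j\leq J$. The terms $j>J$ of
  $I(L)=\sum_{j\geq1}L^{2j}/(2j\,(2j)!)$ add up to $o(I(L))$.
  So~\eqref{eq:conn} gives $\mathbb E\,N^{\min}_X(L)\geq(1-o(1))I(L)$.

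  In the other direction, $N^{\min}_X\leq N^{\mathrm{ns}}_X$. We also have
  $V_{g-1,2}(\ell,\ell)\leq V_{g-1,2}\,\Sh(\ell)^2$, see~\cite{Mir13,MP19}.
  By~\eqref{eq:mirz}, it follows that
  $\mathbb E\,N^{\mathrm{ns}}_X(L)\leq I(L)\,V_{g-1,2}/V_{g,0}$.
\end{proof}

\section{Conclusion and discussion}\label{sec:concl}

Cutting along minimal cuts factorizes the matrix that counts maps with
entrances and exits, and orthogonal polynomials compute the factors.
Hyperbolic surfaces obey the same recursion with integrals in place of sums.
This is how an identity about maps yields the volumes~\eqref{eq:vol} and the
mean value formula~\eqref{eq:siegel}. We end with three questions that are
not settled here.

First, our proof of Theorem~\ref{thm:vol} is indirect. It does not explain
geometrically why a handle can be traded for two cusps, nor why the mean
volume of the stable ball in genus $g$ involves spheres with $2g$ cusps. A
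volume preserving construction would be of interest, already in genus $0$.

Second, one may ask for the volume of the surfaces that carry a flow of
speed at most $1$ with arbitrary prescribed fluxes through the boundaries.
Theorem~\ref{thm:vol} corresponds to the case where all boundaries are
saturated. The corrections found for the sphere with four boundaries
resemble the boundary terms in Pixton's formula for the double ramification
cycle~\cite{JPPZ17}. We have not proved a general link.

Third, we expect an analogue of Theorem~\ref{thm:siegel} for large random
maps of fixed genus, hence for Brownian surfaces. Theorem~\ref{thm:schur}
supplies the enumerative input. What remains is to control the degenerate
gluings that occur when an entrance touches the exit to which it is glued.

\begin{thebibliography}{BGMe26}

\bibitem[Bar21]{Bar21} S.~Barazer, \emph{Cutting orientable ribbon graphs},
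  preprint, 2021.

\bibitem[BIZ80]{BIZ80} D.~Bessis, C.~Itzykson and J.-B.~Zuber,
  \emph{Quantum field theory techniques in graphical enumeration}, Adv.\
  Appl.\ Math.\ 1 (1980).

\bibitem[BGMe26]{BGMe26} G.~Borot, A.~Giacchetto and L.~Merkens, \emph{A
    bijective topological recursion for maps}, arXiv:2608.00117.

\bibitem[BG12]{BG12} J.~Bouttier and E.~Guitter, \emph{Planar maps and
    continued fractions}, Comm.\ Math.\ Phys.\ 309 (2012).

\bibitem[BG14]{BG14} J.~Bouttier and E.~Guitter, \emph{On irreducible maps
    and slices}, Combin.\ Probab.\ Comput.\ 23 (2014).

\bibitem[BGM22]{BGM22} J.~Bouttier, E.~Guitter and G.~Miermont,
  \emph{Bijective enumeration of planar bipartite maps with three tight
    boundaries, or how to slice pairs of pants}, Ann.\ H.~Lebesgue 5 (2022).

\bibitem[BGM24]{BGM24} J.~Bouttier, E.~Guitter and G.~Miermont,
  \emph{Enumeration of maps with tight boundaries and the Zhukovsky
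    transformation}, arXiv:2406.13528.

\bibitem[BZ24]{BZ24} T.~Budd and B.~Zonneveld, \emph{Topological recursion
    of the Weil--Petersson volumes of hyperbolic surfaces with tight
    boundaries}, J.~Math.\ Phys.\ 65 (2024).

\bibitem[DN25]{DN25} N.~Do and P.~Norbury, \emph{A $q$-analogue of
    Mirzakhani's recursion for Weil--Petersson volumes}, preprint, 2025.

\bibitem[Eyn16]{Eyn16} B.~Eynard, \emph{Counting surfaces}, Birkh\"auser,
  2016.

\bibitem[EO07]{EO07} B.~Eynard and N.~Orantin, \emph{Weil--Petersson volume
    of moduli spaces, Mirzakhani's recursion and matrix models},
  arXiv:0705.3600.

\bibitem[GMM25]{GMM25} A.~Giacchetto, P.~Maity and E.~Mazenc, \emph{Matrix
    correlators as discrete volumes of moduli space~I}, preprint, 2025.

\bibitem[JPPZ17]{JPPZ17} F.~Janda, R.~Pandharipande, A.~Pixton and
  D.~Zvonkine, \emph{Double ramification cycles on the moduli spaces of
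    curves}, Publ.\ Math.\ IH\'ES 125 (2017).

\bibitem[LT04]{LT04} A.~Lascoux and J.-Y.~Thibon, \emph{Vertex operators and
    the class algebras of symmetric groups}, J.~Math.\ Sci.\ 121 (2004).

\bibitem[Mas97]{Mas97} D.~Massart, \emph{Stable norms of surfaces: local
    structure of the unit ball at rational directions}, Geom.\ Funct.\
  Anal.\ 7 (1997).

\bibitem[MP17]{MP17} D.~Massart and H.~Parlier, \emph{On the homology length
    spectrum of surfaces}, Int.\ Math.\ Res.\ Not.\ (2017).

\bibitem[MR95]{MR95} G.~McShane and I.~Rivin, \emph{A norm on homology of
    surfaces and counting simple geodesics}, Int.\ Math.\ Res.\ Not.\
  (1995).

\bibitem[Mir07]{Mir07} M.~Mirzakhani, \emph{Simple geodesics and
    Weil--Petersson volumes of moduli spaces of bordered Riemann surfaces},
  Invent.\ Math.\ 167 (2007).

\bibitem[Mir13]{Mir13} M.~Mirzakhani, \emph{Growth of Weil--Petersson
    volumes and random hyperbolic surfaces of large genus}, J.~Differential
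  Geom.\ 94 (2013).

\bibitem[MP19]{MP19} M.~Mirzakhani and B.~Petri, \emph{Lengths of closed
    geodesics on random surfaces of large genus}, Comment.\ Math.\ Helv.\ 94
  (2019).

\bibitem[MZ15]{MZ15} M.~Mirzakhani and P.~Zograf, \emph{Towards large genus
    asymptotics of intersection numbers on moduli spaces of curves}, Geom.\
  Funct.\ Anal.\ 25 (2015).

\bibitem[Sie45]{Sie45} C.~L.~Siegel, \emph{A mean value theorem in geometry
    of numbers}, Ann.\ of Math.\ 46 (1945).

\bibitem[Yak23]{Yak23} I.~Yakovlev, \emph{Contribution of $n$-cylinder
    square-tiled surfaces to Masur--Veech volume of $\mathcal H(2g-2)$},
  Geom.\ Funct.\ Anal.\ 33 (2023).

\end{thebibliography}

\end{document}
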